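\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{plain}
\newtheorem*{TheoA}{Theorem A}
\newtheorem*{TheoB}{Theorem B}
\newtheorem*{TheoC}{Theorem C}
\newtheorem*{CorBone}{Corollary B1}
\newtheorem*{CorBtwo}{Corollary B2}
\numberwithin{equation}{section}

\newcommand{\G}{\mathrm{G}}
\newcommand{\Lv}{\mathrm{L}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Idempotent multipliers on compact Lie groups]{Idempotent multipliers and mean convergence\\ on compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

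\begin{abstract}
A central multiplier on a compact group multiplies each term of the Fourier series by a scalar. Given $1<p\neq 2<\infty$, we prove that the symbol of an $L_p$-bounded central multiplier on a compact connected Lie group is asymptotically invariant under the simple roots, at a logarithmic rate. On semisimple groups this classifies the central $L_p$-idempotents: all of them are measures, in sharp contrast with tori. As an application, we settle the mean convergence problem for arbitrary partial sums. The Fourier series on a compact Lie group converges in $L_p$ along some sequence of finite sets of irreducible representations if and only if the identity component is abelian. We also obtain an $L_p$ form of Littlewood's conjecture, and the analogous classification for spherical harmonics. The proofs adapt the noncommutative Meyer lemma of Parcet, de la Salle and Tablate.
\end{abstract}

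\maketitle

\section*{Introduction}

The Fourier series of a function on a compact group $\G$ has one term for each irreducible representation, and these terms come in no preferred order. Every finite subset $E$ of the dual $\widehat{\G}$ gives a partial sum
\[ S_E f = \sum_{\pi \in E} d_\pi \, \chi_\pi * f, \]
where $d_\pi$ and $\chi_\pi$ are the dimension and the character of $\pi$. Call \emph{exhaustion} a sequence of finite sets $E_n$ such that each $\pi$ lies in $E_n$ for all large $n$. The mean convergence problem asks for an exhaustion with $S_{E_n}f \to f$ in $L_p(\G)$ for every $f \in L_p(\G)$. On tori the answer depends on the shape of the sets. Cubes work for $1<p<\infty$ by the theorem of M.~Riesz. In dimension at least two, balls fail for all $p \neq 2$ by Fefferman's theorem \cite{Fe}.

On semisimple Lie groups the natural shapes were ruled out long ago. Balls fail for $p \neq 2$ by transplantation to Euclidean space \cite{Mi,KST}, and Stanton and Tomas \cite{ST} proved that dilated polyhedra fail too. For sets of arbitrary shape, Giulini, Soardi and Travaglini \cite{GST1,GST2} obtained divergence theorems from the norms of characters, when $p$ is far from $2$. Tests on central functions cannot reach the exponents near $2$, where polyhedral sums of central functions do converge \cite{Sta}. To our knowledge, the problem for arbitrary exhaustions has remained open in that range, even on $\SU(2)$, where it is $3/2<p<3$.

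A second problem lies behind the first. For which sets $E \subset \widehat{\G}$, finite or not, is $S_E$ bounded on $L_p(\G)$? By Rudin's averaging argument \cite{Ru1}, this amounts to describing the complemented closed two-sided ideals of $L_p(\G)$. For $p=1$ one is looking for central idempotent measures, which were determined by Cohen \cite{Co} for abelian groups and by Ragozin and Rider \cite{Ra,Ri} beyond. For $1<p<\infty$, the circle already carries many more idempotents, such as half-lines and arbitrary unions of dyadic blocks.

We solve both problems by means of one inequality. Let $\G$ be a compact connected Lie group with simple roots $\Delta$. Identify $\widehat{\G}$ with the set of dominant weights, and write $\lambda_\alpha = 2\langle \lambda,\alpha\rangle/|\alpha|^2 \in \N$ for the coordinate of $\lambda$ at $\alpha \in \Delta$. Given a bounded symbol $m \colon \widehat{\G} \to \C$, the \emph{central multiplier} $S_m$ multiplies the $\lambda$-th term of the Fourier series by $m(\lambda)$. Its norm on $L_p(\G)$ is denoted by $\|m\|_{M_p}$.

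\begin{TheoA}
There is a constant $C$, depending only on $\G$, such that
\[ \big| m(\lambda) - m(\lambda-\alpha) \big| \le C \, \|m\|_{M_p} \, (\log \lambda_\alpha)^{-|\frac1p-\frac12|} \]
for all $1<p<\infty$, all symbols $m$, all $\alpha \in \Delta$ and all $\lambda \in \widehat{\G}$ with $\lambda_\alpha \ge 2$.
\end{TheoA}

Two features of Theorem A are essential. First, it compares adjacent weights. Passing to the Lie algebra by rescaling, as in \cite{KST,DG}, only retains the local density of a set $E$, and this density may decrease from $1$ to $0$ as slowly as one likes. Second, nothing is assumed about the other coordinates of $\lambda$, so the estimate holds on the walls of the Weyl chamber.

The idea of the proof comes from the work of Parcet, de la Salle and Tablate on idempotent Schur multipliers \cite{PST}. They showed that Meyer's lemma \cite[Lemma 1]{Fe} does not need a Euclidean Fourier transform. A symbol can be blown up at several points sharing one coordinate, in a different chart at each point. The tangent models then satisfy a joint square function inequality, which is tested on Besicovitch sets. Here the shared coordinate is the point of $\G$, and the points are conjugates of $\lambda$. We perform the blow-up by tensoring with a highest weight vector, which preserves the lattice scale. The tangent models turn out to be convolutions along conjugates of a Levi subgroup. A Besicovitch construction shows that they nearly commute with the coefficients of the adjoint representation, and one such commutator equals $m(\lambda)-m(\lambda-\alpha)$ times a fixed function.

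The closest results of this kind are Euclidean. Kenig and Tomas \cite{KT} used Besicovitch sets to exclude symbols which are constant on parallel parabolas. Recently de la Salle \cite{dlS} refined Fefferman's argument and that of \cite{PST} into regularity estimates for radial Fourier multipliers and zonal Schur multipliers, with the same logarithmic exponent as above. Those estimates control oscillations of a symbol of one continuous variable. On $\widehat{\G}$ the control is pointwise, and for idempotents it yields a complete classification. Let $\Delta_1,\dots,\Delta_s$ be the components of the Dynkin diagram and set $|\lambda|_k = \max_{\alpha \in \Delta_k} \lambda_\alpha$.

\begin{TheoB}
Let $p \in (1,\infty)\setminus\{2\}$ and let $\G$ be a compact connected semisimple Lie group. The following are equivalent for $E \subset \widehat{\G}$:
\begin{enumerate}
\item \emph{$L_p$-boundedness.} The projection $S_E$ is bounded on $L_p(\G)$.
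\item \emph{Periodicity at infinity.} There is $N_0$ such that $\chi_E(\lambda)=\chi_E(\lambda')$ whenever $\lambda-\lambda' \in \Z\Delta_k$ and $|\lambda|_k, |\lambda'|_k \ge N_0$ for some $k$.
\item \emph{Measure representation.} $S_E$ is the convolution with a finite measure.
\end{enumerate}
\end{TheoB}

The equivalence of (2) and (3) is in substance contained in \cite{Ra,Ri}, and the new implication is (1)$\Rightarrow$(2). It says that $L_p(\G)$ has no more complemented ideals than $L_1(\G)$. When $\G$ is simple, (2) means that, outside a finite set, membership in $E$ depends only on the central character. If moreover the center is trivial, then $E$ is finite or cofinite.

For finite sets we get a lower bound which depends only on the cardinality. It is an $L_p$ analogue of Littlewood's conjecture, proved on the circle for $p=1$ in \cite{Ko,MPS}. No such bound holds on the circle for $1<p<\infty$.

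\begin{CorBone}
Let $\G$ be a compact connected semisimple Lie group. There is $c>0$ such that, for all $p \in (1,\infty)\setminus\{2\}$ and every nonempty finite set $E \subset \widehat{\G}$,
\[ \big\| S_E \colon L_p(\G) \to L_p(\G) \big\| \ge c \, (\log |E|)^{|\frac1p-\frac12|}. \]
\end{CorBone}

\begin{CorBtwo}
Let $p \in (1,\infty)\setminus\{2\}$ and let $\G$ be a compact Lie group with identity component $\G_0$.
\begin{itemize}
\item[i)] If $\G_0$ is abelian, there is an exhaustion along which the Fourier series of every $f \in L_p(\G)$ converges in $L_p(\G)$.
\item[ii)] If $\G_0$ is not abelian, then for every exhaustion there is $f \in L_p(\G)$ with $\sup_n \|S_{E_n}f\|_p=\infty$.
\item[iii)] If $\G_0$ is not abelian and $p<2$, then for every exhaustion there is $f \in L_p(\G)$ with $\sup_n |S_{E_n}f|=\infty$ almost everywhere.
\end{itemize}
\end{CorBtwo}

The same method applies to spherical harmonics. For $E \subset \N$, let now $S_E$ be the orthogonal projection of $L_2(\Sph^d)$ onto the harmonics with degree in $E$.

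\begin{TheoC}
Let $p \in (1,\infty)\setminus\{2\}$ and $d \ge 2$. Then $S_E$ is bounded on $L_p(\Sph^d)$ if and only if $E$ differs by a finite set from $\emptyset$, $2\N$, $2\N+1$ or $\N$. For finite sets, the norm of $S_E$ tends to infinity with $\max E$. In particular, no ordering or grouping of the degrees makes spherical harmonic expansions converge in $L_p(\Sph^d)$.
\end{TheoC}

The paper has two sections. Theorem A is proved in Section~\ref{sec:central}, using only standard facts on highest weights \cite{Kn}. Section~\ref{sec:idem} deduces Theorem B and its corollaries, proves Theorem C, and ends with the questions that we leave open.

\section{Central multipliers}\label{sec:central}

After fixing the notation, we prove Theorem A in three steps. We identify the tangent model of $S_m$ at a large weight, we show that it is almost local in a suitable coordinate, and we convert this into a commutator estimate.

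\subsection{Central multipliers}

In this section $\G$ is a compact connected Lie group with Haar probability measure $\mu$, and $C$ denotes constants depending only on $\G$. Fix an $\Ad$-invariant inner product on the Lie algebra $\mathfrak{g}$ and a Cartan subalgebra $\mathfrak{t}$. Let $R$ be the right regular representation, $R(x)f(g)=f(gx)$. Then $S_m$ acts by $m(\lambda)$ on the isotypic component of $R$ of type $\pi_\lambda$, and it commutes with left and right translations.

We have $\|m\|_\infty \le \|m\|_{M_p}$. The adjoint of $S_m$ is $S_{\overline m}$, which is conjugate to $S_m$ by the isometry $f(g) \mapsto \overline{f(g^{-1})}$. Hence $\|m\|_{M_p}=\|m\|_{M_{p'}}$, and \emph{we assume throughout this section that $1<p<2$}. We write
\[ \theta = \frac1p-\frac12. \]
By the Marcinkiewicz--Zygmund theorem, $S_m$ has the same norm on functions with values in a Hilbert space.

Let $\rho$ be the half-sum of the positive roots. Choose unit root vectors $e_\beta \in \mathfrak{g}_\C$ so that $e_{-\beta}$ acts as $e_\beta^*$ in unitary representations. The Casimir operator $\Omega$ acts on $\pi_\lambda$ by the scalar $c(\lambda)=|\lambda|^2+2\langle\lambda,\rho\rangle$, and $\langle R(\Omega) f,f\rangle = \|\nabla f\|_2^2$. On a vector $\xi$ of weight $\nu$ we have
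\begin{equation}\label{eq:casimir}
\Omega\xi = c(\nu)\xi + 2\sum_{\beta>0} e_\beta^* e_\beta \xi.
\end{equation}

\subsection{Proof of Theorem A: Blow-up along a Levi subgroup}

Fix $m$, $\alpha \in \Delta$ and $\lambda \in \widehat{\G}$, and put $N=\lambda_\alpha \ge 2$. Take $Z \in \mathfrak{t}$ on which $\alpha$ equals $1$ and the other simple roots vanish. Its centralizer $\Lv$ is a connected subgroup of maximal rank, with simple roots $\Delta\setminus\{\alpha\}$. Its irreducible representations are indexed by the weights $\nu$ with $\nu_\beta \ge 0$ for all simple $\beta \neq \alpha$.

Let $T$ be the operator on $L_2(\G)$ which acts on the $\nu$-isotypic component of $R|_\Lv$ by $m(\nu)$ if $\nu \in \widehat{\G}$, and by $0$ otherwise. We have $\|T\| \le \|m\|_\infty$, and
\begin{equation}\label{eq:module}
T(bF) = b\,TF \quad \text{if $b$ is bounded and right $\Lv$-invariant},
\end{equation}
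because multiplication by $b$ commutes with $R(\Lv)$. Finally, let $v$ be a unit highest weight vector in the space $V$ of $\pi_\lambda$, and set
\[ \Phi \colon \G \to V, \qquad \Phi(g)=\pi_\lambda(g)v. \]
Note that $|\Phi|=1$ everywhere. The next lemma says that $T$ is the tangent model of $S_m$ at $\lambda$.

\begin{lem}\label{lem:blowup}
For every Lipschitz function $f \colon \G \to \C$,
\[ \big\| (S_m-T)(f\Phi) \big\|_{L_2(\G;V)} \le C \|m\|_\infty N^{-\frac12} \|\nabla f\|_2. \]
\end{lem}

\begin{proof}
Write $f=f'+f''$, where $f'$ is the sum of the components of $f$ of type $\pi_\sigma$ with $|\sigma| \le |\alpha|N/4$. Since $c(\sigma) \ge |\sigma|^2$, we have $\|f''\|_2 \le CN^{-1}\|\nabla f\|_2$, which settles the contribution of $f''$. We also have $\|\nabla f'\|_2 \le \|\nabla f\|_2$.

Decompose $F=f'\Phi$ as a finite orthogonal sum $\sum F_{\kappa\nu}$, where $F_{\kappa\nu}$ has type $\kappa$ under $R(\G)$ and type $\nu$ under $R(\Lv)$. Let $V_0$ be the irreducible $\Lv$-module generated by $v$. The types $\nu$ which occur are constituents of $\pi_\sigma|_\Lv \otimes V_0$ with $\sigma$ as above. They are therefore of the form $\lambda+\omega$ with $\omega$ a weight of $\pi_\sigma$, so that $|\omega| \le |\alpha|N/4$. It follows that $\nu_\alpha \ge N/2$. In particular $\nu \in \widehat{\G}$, and
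\begin{equation}\label{eq:difference}
(S_m-T)F = \sum_{\kappa \neq \nu} \big(m(\kappa)-m(\nu)\big) F_{\kappa\nu}.
\end{equation}

Let $\mathcal{N}$ be the set of positive roots which are not roots of $\Lv$. The vectors $e_\beta$ with $\beta \in \mathcal{N}$ form an orthonormal basis of an $\Ad(\Lv)$-invariant subspace, so $Q=2\sum_{\beta\in\mathcal{N}} e_\beta^*e_\beta$ commutes with $\Lv$. By \eqref{eq:casimir}, $Q$ acts by $c(\kappa)-c(\nu)$ on the $\Lv$-highest vectors of weight $\nu$ in $\pi_\kappa$, hence on the whole $(\kappa,\nu)$-component. Since $R(e_\beta)\Phi=0$ for $\beta>0$, we obtain
\begin{equation}\label{eq:energy}
\sum_{\kappa,\nu} \big(c(\kappa)-c(\nu)\big) \|F_{\kappa\nu}\|_2^2 = 2\sum_{\beta\in\mathcal{N}} \big\| R(e_\beta)f' \big\|_2^2 \le C\|\nabla f\|_2^2.
\end{equation}

Suppose that $F_{\kappa\nu}\neq0$. Then $\pi_\kappa$ contains an $\Lv$-highest vector $\xi$ of weight $\nu$, and $\kappa-\nu=\sum_{\beta\in\Delta} q_\beta\beta$ with $q_\beta \in \N$. If $q_\alpha=0$, then $\nu+\alpha$ is not a weight of $\pi_\kappa$. In that case $\xi$ is killed by every simple root vector, and $\nu=\kappa$. Thus $\kappa\neq\nu$ forces $q_\alpha \ge 1$. As $\kappa$, $\nu$ and $\rho$ are dominant, we then have
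\[ c(\kappa)-c(\nu) = \sum_{\beta\in\Delta} q_\beta \langle \beta, \kappa+\nu+2\rho \rangle \ge \langle\alpha,\nu\rangle \ge |\alpha|^2N/4. \]
Together with \eqref{eq:energy}, this gives $\sum_{\kappa\neq\nu}\|F_{\kappa\nu}\|_2^2 \le CN^{-1}\|\nabla f\|_2^2$. The lemma follows from \eqref{eq:difference}.
\end{proof}

We can now state the form of Meyer's lemma that we need. Its $j$-th component involves $R(k_j)TR(k_j)^{-1}$, which is a convolution along the subgroup $k_j\Lv k_j^{-1}$.

\begin{lem}\label{lem:meyer}
For finitely many elements $k_j \in \G$ and Lipschitz functions $f_j$,
\begin{multline*}
\Big\| \Big( \sum_j \big| T(f_j\Phi)(\,\cdot\,k_j) \big|^2 \Big)^{\frac12} \Big\|_p \le \|m\|_{M_p} \Big\| \Big( \sum_j \big| f_j(\,\cdot\,k_j) \big|^2 \Big)^{\frac12} \Big\|_p \\ + C\|m\|_{M_p} N^{-\frac12} \Big( \sum_j \|\nabla f_j\|_2^2 \Big)^{\frac12}.
\end{multline*}
\end{lem}

\begin{proof}
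Apply $S_m$ to the Hilbert space valued function $g \mapsto ((f_j\Phi)(gk_j))_j$. Since $S_m$ commutes with right translations and $|\Phi|=1$, this gives the inequality with $S_m$ in place of $T$ and without the last term. The error made in replacing $S_m$ by $T$ is estimated in $L_2$ by Lemma~\ref{lem:blowup}, and the $L_p$-norm is at most the $L_2$-norm.
\end{proof}

\subsection{Proof of Theorem A: Boundedness implies almost locality}

We use the classical Perron tree, in a digital form like that of Keich \cite{Ke}.

\begin{lem}\label{lem:perron}
Let $n \ge 1$ and $M=4^n$. There are $M$ affine functions $\ell_j(t)=s_jt+b_j$, with $0 \le s_j \le 1$ and $|b_j| \le 2$, such that:
\begin{itemize}
\item[(a)] If $t \ge 3$ and $j \neq j'$, then $|\ell_j(t)-\ell_{j'}(t)| \ge 1/M$.
\item[(b)] If $|t| \le 2$, the $1/M$-neighbourhood of $\{\ell_j(t)\}_j$ has measure at most $26/n$.
\end{itemize}
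\end{lem}

\begin{proof}
Put $\tau_k=\min\{2,-2+4k/n\}$ for $k \ge 0$, and define
\[ \ell_j(t)=\sum_{k=1}^{2n} j_k 2^{-k}(t-\tau_k), \qquad j \in \{0,1\}^{2n}. \]
If $t \ge 3$, the numbers $t-\tau_k$ are nonincreasing and at least $1$. So, if $j$ and $j'$ first differ at the digit $k$, then
\[ |\ell_j(t)-\ell_{j'}(t)| \ge (t-\tau_k)\Big(2^{-k}-\sum_{k<l\le 2n}2^{-l}\Big) \ge 4^{-n}. \]
If $|t| \le 2$, choose $0 \le k \le n$ with $|t-\tau_k| \le 4/n$. Then $|t-\tau_l| \le 4(l-k+1)/n$ for $l>k$, so the digits after the $k$-th contribute at most $12\cdot2^{-k}/n$. The neighbourhood in (b) is thus covered by $2^k$ intervals of radius $12\cdot2^{-k}/n+4^{-n}$. Their total length is at most $24/n+2^{1-n} \le 26/n$.
\end{proof}

Let $X,\eta \in \mathfrak{g}$ have norm at most $1$, and consider the functions
\[ y(g)=\langle \Ad_g Z,\eta\rangle, \qquad h(g)=\langle \Ad_g[X,Z],\eta\rangle. \]
The function $y$ is right $\Lv$-invariant. There is $C_1 \ge 1$, depending only on $\G$, with
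\begin{equation}\label{eq:taylor}
\big| y(g\exp sX)-y(g)-sh(g) \big| \le C_1s^2, \qquad \big| h(g\exp sX)-h(g) \big| \le C_1|s|.
\end{equation}
So, for small $s$, the level sets of $y(\,\cdot\,\exp sX)$ are nearly straight lines in the coordinates $(h,y)$. This allows us to use the planar construction. Set $\varphi(t)=(1-|t|)_+$.

\begin{prop}\label{prop:local}
Let $n \ge 1$ and $M=4^n$, and assume that $N \ge M^{20}$. Let $|a| \le 2$ and $1/n \le \delta \le 1$, and put $t=(h-a)/\delta$. Then
\[ \Big\| \chi_{\{|t|\ge4\}} \, T\big(\varphi(t)\Phi\big) \Big\|_p \le C\|m\|_{M_p} \Big( n^{-\theta} \mu\{|t|\le2\}^{\frac1p} + M^{-2} \Big). \]
\end{prop}

\begin{proof}
Write $U=T(\varphi(t)\Phi)$. Replacing $(X,a)$ by $(-X,-a)$ changes the sign of $t$ and leaves $U$ unchanged, so it is enough to estimate $U$ on $\{t \ge 4\}$. With $s_j,b_j$ as in Lemma~\ref{lem:perron}, define
\[ \varepsilon=\frac{\delta}{8C_1M}, \qquad k_j=\exp(\varepsilon s_jX), \qquad y_j=\frac{y-\varepsilon s_ja}{\varepsilon\delta}+b_j. \]
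The functions $y_j$ are right $\Lv$-invariant, and \eqref{eq:taylor} gives
\begin{equation}\label{eq:lines}
\Big| y_j(gk_j)-\frac{y(g)}{\varepsilon\delta}-\ell_j(t(g)) \Big| \le \frac1{8M}, \qquad \big| t(gk_j)-t(g) \big| \le 1.
\end{equation}
Let $\Psi(u)=\varphi(4Mu)$, so that $M\|\Psi\|_p^p \ge 1/6$ and $M\|\Psi\|_2^2 \le 1$. For $u \in \R$ put
\[ f_j^u=\varphi(t)\,\Psi(y_j-u). \]
By \eqref{eq:module} we have $T(f_j^u\Phi)=\Psi(y_j-u)U$. By \eqref{eq:lines},
\begin{equation}\label{eq:support}
\Psi\big(y_j(gk_j)-u\big) \neq 0 \quad \Longrightarrow \quad \Big| u-\frac{y(g)}{\varepsilon\delta}-\ell_j(t(g)) \Big| < \frac1{2M}.
\end{equation}
Since $1/\delta \le n \le M$, we have $1/(\varepsilon\delta) \le CM^3$. Hence $\|\nabla f_j^u\|_\infty \le CM^4$, and all the functions $\Psi(y_j-u)$ vanish for $u$ outside an interval $I$ of length at most $CM^3$. We apply Lemma~\ref{lem:meyer} to $(f_j^u)_j$ for each $u \in I$, and take the $L_p$-norm in $u$. Let us estimate the three resulting terms.

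\emph{The error term} is at most $C\|m\|_{M_p}N^{-1/2}M^{1/2}M^4M^3 \le C\|m\|_{M_p}M^{-2}$.

\emph{The left-hand side.} If $t(g) \ge 3$, then by \eqref{eq:support} and Lemma~\ref{lem:perron}(a) at most one index $j$ contributes at each $(g,u)$. The $p$-th power of the left-hand side is therefore at least
\[ \sum_j \|\Psi\|_p^p \int_{\{t\ge3\}} |U(gk_j)|^p \, d\mu(g) \ge \frac16 \int_{\{t\ge4\}} |U|^p \, d\mu. \]
Here we used that $t(gk_j) \ge 4$ implies $t(g) \ge 3$.

\emph{The main term.} The function $A(g,u)=\sum_j|f_j^u(gk_j)|^2$ vanishes unless $|t(g)| \le 2$. For such $g$, \eqref{eq:support} and Lemma~\ref{lem:perron}(b) show that $A(g,\cdot)$ is supported in a set of measure at most $26/n$. Its integral is at most $M\|\Psi\|_2^2 \le 1$. By H\"older's inequality,
\[ \iint A(g,u)^{\frac p2} \, du \, d\mu(g) \le (26/n)^{1-\frac p2} \, \mu\{|t|\le2\}. \]
Since $1-p/2=p\theta$, the three estimates prove the proposition.
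\end{proof}

\subsection{Proof of Theorem A: Almost locality implies slow variation}

The next lemma rebuilds a commutator from off-diagonal pieces. Set $\psi=\chi_{[4,5]}-\chi_{[-5,-4]}$.

\begin{lem}\label{lem:commutator}
Let $T$ be any bounded operator on $L_2(\mathrm{X};V)$, where $\mathrm{X}$ is a standard probability space and $V$ is finite-dimensional. Let $h \colon \mathrm{X} \to [-1,1]$ be measurable, and put $\varphi_{a,\delta}=\varphi((h-a)/\delta)$ and $\psi_{a,\delta}=\psi((h-a)/\delta)$. For an absolute constant $\gamma>0$ and all $F,F' \in L_2(\mathrm{X};V)$,
\[ \big\langle [h,T]F,F' \big\rangle = \frac1\gamma \int_0^1 \int_\R \big\langle T(\varphi_{a,\delta}F), \psi_{a,\delta}F' \big\rangle \, da \, \frac{d\delta}\delta. \]
Moreover, the inner integral is bounded by $2\delta\|T\|\|F\|_2\|F'\|_2$.
\end{lem}

\begin{proof}
The last assertion follows from the Cauchy--Schwarz inequality, which gives
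\begin{equation}\label{eq:dominated}
\int_\R \|\varphi_{a,\delta}F\|_2 \|\psi_{a,\delta}F'\|_2 \, da \le \delta\|\varphi\|_2\|\psi\|_2\|F\|_2\|F'\|_2.
\end{equation}
The function $\Gamma(r)=\int\psi(r+x)\varphi(x)\,dx$ is odd, supported in $3\le|r|\le6$, and nonnegative for $r>0$. Let $\gamma=\int_0^\infty\Gamma(r)r^{-2}dr>0$. For $s,s' \in [-1,1]$,
\[ \int_0^1\int_\R \psi\Big(\frac{s-a}\delta\Big)\varphi\Big(\frac{s'-a}\delta\Big) \, da \, \frac{d\delta}\delta = \int_0^\infty \Gamma\Big(\frac{s-s'}\delta\Big) \, d\delta = \gamma(s-s'). \]
If $T$ has finite rank, it has a square integrable kernel and the formula follows from Fubini's theorem. A general $T$ is the strong limit of a bounded sequence of finite rank operators, and \eqref{eq:dominated} allows us to pass to the limit.
\end{proof}

We now finish the proof of Theorem A. If $N<4^{20}$, it follows from the bound $\|m\|_\infty \le \|m\|_{M_p}$. Otherwise let $n \ge 1$ be the largest integer with $4^{20n} \le N$.

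Write $e_{-\alpha}=Y_1+iY_2$ with $Y_1,Y_2 \in \mathfrak{g}$. The map $\ad Z$ acts on the plane spanned by $Y_1,Y_2$ as a rotation by a right angle. So each of these vectors is of the form $[X,Z]$ with $|X| \le 1$. Take $\eta=Y_1/|Y_1|$ and define
\[ h_r(g)=\langle\Ad_gY_r,\eta\rangle \quad (r=1,2), \qquad H=h_1+ih_2. \]
Then $|H| \le 1$, and $\|H\|_2$ is a positive constant which depends only on $\G$ and $\alpha$.

Under $R$, the function $\Phi$ is an $\Lv$-highest vector of weight $\lambda$. Since $[e_\beta,e_{-\alpha}]=0$ for simple $\beta\neq\alpha$, the function $H\Phi$ is an $\Lv$-highest vector of weight $\lambda-\alpha$. Both weights are dominant, so $T\Phi=m(\lambda)\Phi$ and $T(H\Phi)=m(\lambda-\alpha)H\Phi$. Consequently
\begin{equation}\label{eq:jump}
\big( m(\lambda)-m(\lambda-\alpha) \big) \|H\|_2^2 = \big\langle [h_1,T]\Phi,H\Phi \big\rangle + i\big\langle [h_2,T]\Phi,H\Phi \big\rangle.
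\end{equation}

Apply Lemma~\ref{lem:commutator} with $h=h_1$ or $h_2$, $F=\Phi$ and $F'=H\Phi$. The scales $\delta \le 1/n$ contribute at most $C\|m\|_\infty/n$. Let $1/n \le \delta \le 1$. The integrand vanishes unless $|a| \le 2$. In that case, Proposition~\ref{prop:local} and H\"older's inequality give
\[ \big| \big\langle T(\varphi_{a,\delta}\Phi), \psi_{a,\delta}H\Phi \big\rangle \big| \le C\|m\|_{M_p} \Big( n^{-\theta}\mu\{|h-a|\le5\delta\} + M^{-2} \Big). \]
Since $\int\mu\{|h-a|\le5\delta\}\,da=10\delta$, these scales contribute at most
\[ C\|m\|_{M_p} \big( n^{-\theta}+M^{-2}\log n \big). \]
Thus \eqref{eq:jump} is bounded by $C\|m\|_{M_p}n^{-\theta}$. As $n$ is comparable to $\log N$, Theorem A is proved. \hfill $\square$

\begin{rem}
Roots cannot be replaced by arbitrary weights in Theorem A. Translation by a central element is an isometry of $L_p(\G)$, and its symbol is invariant under the root lattice but not, in general, under the weight lattice.
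\end{rem}

\section{Idempotent multipliers and Fourier series}\label{sec:idem}

Theorem A shows that an integer valued symbol cannot jump along a simple root whose coordinate is large. We first check that such steps are enough to travel far out in the Weyl chamber, even when starting on a wall.

\subsection{Paths in the Weyl chamber}

Let $\G$ be compact and connected, and let $K \ge 2$. Say that two dominant weights are \emph{$K$-linked} if they are joined by a finite chain of dominant weights in which consecutive terms have the form $\{\nu,\nu-\alpha\}$, with $\alpha \in \Delta$ and $\nu_\alpha \ge K$.

\begin{lem}\label{lem:paths}
There is a constant $C_0$, depending only on $\G$, such that $\lambda,\lambda' \in \widehat{\G}$ are $K$-linked whenever $\lambda-\lambda' \in \Z\Delta_k$ and $|\lambda|_k,|\lambda'|_k \ge C_0K$ for some $k$.
\end{lem}

\begin{proof}
We first move away from the walls. Suppose that $\nu_\alpha \ge 8K$, and subtract $\alpha$ from $\nu$ exactly $\lfloor\nu_\alpha/4\rfloor$ times. All these steps are allowed. The coordinate at $\alpha$ keeps at least half of its value, no other coordinate decreases, and the coordinates at the neighbours of $\alpha$ in the Dynkin diagram gain at least $\nu_\alpha/8$.

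List the $r$ roots of $\Delta_k$, starting with one where $\lambda_\alpha=|\lambda|_k$, so that each later root is adjacent to an earlier one. Starting from $\lambda$, apply the above operation once to each root in turn. By induction, the $q$-th root has coordinate at least $8^{1-q}|\lambda|_k$ when its turn comes. If $C_0 \ge 8^r$, we conclude that $\lambda$ is $K$-linked to a weight $\nu \in \lambda+\Z\Delta_k$ whose coordinates on $\Delta_k$ are all at least $8^{-r}C_0K$. In the same way we obtain $\nu'$ from $\lambda'$.

Write $\nu'-\nu=\sum_{\alpha\in\Delta_k}q_\alpha\alpha$ and let $q>\max|q_\alpha|$ be an integer. Consider the weights
\[ \nu+\sum_{\alpha\in\Delta_k}\lfloor lq_\alpha/q\rfloor\alpha, \qquad 0 \le l \le q. \]
Pass from each of them to the next by adding or subtracting one simple root at a time. The resulting chain stays within distance $2\sum_{\alpha\in\Delta_k}|\alpha|$ of the segment $[\nu,\nu']$, and its coordinates outside $\Delta_k$ are constant. If $C_0$ is large enough, its coordinates on $\Delta_k$ remain at least $K$. Hence $\nu$ and $\nu'$ are $K$-linked.
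\end{proof}

\subsection{Idempotent multipliers}

From now on $p \neq 2$ and $\theta=|1/p-1/2|$.

\begin{proof}[Proof of Theorem \emph{B}]
Assume (1). By Theorem A there is $K$ such that $\chi_E$ takes the same value at any two $K$-linked weights. Lemma~\ref{lem:paths} gives (2) with $N_0=C_0K$.

Assume (2). Let $\G_1\times\dots\times\G_s$ be the universal cover of $\G$, with simple factors $\G_k$. Its dual contains $\widehat{\G}$ as a union of classes modulo the root lattice, so (2) still holds for $E$ as a subset of $\widehat{\G}_1\times\dots\times\widehat{\G}_s$. Partition $\widehat{\G}_k$ into finitely many cells as follows. Each weight with $|\lambda|_k<N_0$ is a cell by itself. The other weights are grouped by their class modulo $\Z\Delta_k$, that is, by their central character.

The indicator function of a cell is the symbol of a measure on $\G_k$. For a singleton, this measure is $d_\pi\chi_\pi$. For the other cells, it is a measure carried by the center minus a finite sum of such terms. Applying (2) to one factor at a time, we see that $E$ is a finite disjoint union of products of cells. So $\chi_E$ is the symbol of a finite sum of product measures, and pushing it forward to $\G$ gives (3). The implication (3)$\Rightarrow$(1) is clear.
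\end{proof}

Corollary B1 follows from a slightly more general estimate, which does not require semisimplicity.

\begin{prop}\label{prop:finite}
Let $\G$ be a compact connected Lie group. There is $c>0$ such that, for every finitely supported $m \colon \widehat{\G} \to \Z$,
\[ \|m\|_{M_p} \ge c\,\big(\log(2+\lambda_\alpha)\big)^\theta \quad \text{whenever $m(\lambda)\neq0$ and $\alpha \in \Delta$}. \]
\end{prop}

\begin{proof}
Since $\|m\|_{M_p} \ge 1$, we may assume that $K=\lambda_\alpha/C_0$ is at least $2$. Let $\Delta_k$ contain $\alpha$, and let $\beta$ be the sum of the positive roots in its span. Then $\beta$ is dominant, and by Lemma~\ref{lem:paths} the weight $\lambda$ is $K$-linked to $\lambda+q\beta$ for every $q \in \N$. For large $q$ this weight is outside the support of $m$. So $m$ jumps by at least $1$ at some step of the chain, and Theorem A gives $1 \le C\|m\|_{M_p}(\log K)^{-\theta}$.
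\end{proof}

\begin{proof}[Proof of Corollary \emph{B1}]
If $\G$ is semisimple, a weight is determined by its coordinates. So $E$ contains a weight with some coordinate at least $|E|^{1/|\Delta|}-1$, and Proposition~\ref{prop:finite} applies to $m=\chi_E$.
\end{proof}

\subsection{Fourier series}

We use Stein's maximal principle \cite{Ste} in the following form. Let $1 \le p \le 2$, and let $T_n$ be bounded operators on $L_p(\G)$ which commute with left translations. If $\sup_n|T_nf|$ is finite on a set of positive measure for every $f \in L_p(\G)$, then $f \mapsto \sup_n|T_nf|$ is of weak type $(p,p)$.

\begin{proof}[Proof of Corollary \emph{B2}]
i) The group $\G$ acts on the weight lattice of the torus $\G_0$ through a finite group. Choose an invariant convex polytope $P$ with $0$ in its interior. The weights of each $\pi \in \widehat{\G}$ form one orbit, and we let $E_n$ consist of those $\pi$ whose weights lie in $nP$. This is an exhaustion. On each coset of $\G_0$, the operator $S_{E_n}$ is the ordinary partial sum over $nP$. It is the product of a fixed number of half-space projections, so it is bounded on $L_p$ uniformly in $n$ by the theorem of M.~Riesz. Convergence follows from the density of trigonometric polynomials.

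ii) Let $q$ be the index of $\G_0$. Apply $qS_{E_n}$ to functions supported in $\G_0$ and restrict the result to $\G_0$. This gives the central multiplier on $\G_0$ with symbol
\[ m_n(\lambda)=\sum_{\pi\in E_n} \big[\pi|_{\G_0}:\pi_\lambda\big] \frac{d_\pi}{\dim\pi_\lambda}, \]
and its norm is at most $q\|S_{E_n}\|_{L_p\to L_p}$. The constituents of $\pi|_{\G_0}$ are conjugate under $\G$, so they have the same dimension and $m_n$ is integer valued. It is finitely supported, and for each $\lambda$ we have $m_n(\lambda)\neq0$ for all large $n$. Since $\G_0$ is not abelian, it has a simple root $\alpha$, and $\lambda_\alpha$ can be taken arbitrarily large. Proposition~\ref{prop:finite} shows that $\|S_{E_n}\|_{L_p\to L_p}\to\infty$. The uniform boundedness principle provides $f$.

iii) Otherwise, Stein's principle would make the operators $S_{E_n}$ uniformly of weak type $(p,p)$. They are contractions on $L_2(\G)$, so they would be uniformly bounded on $L_r(\G)$ for $p<r<2$. This contradicts ii).
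\end{proof}

\begin{rem}
Assertions ii) and iii) extend to every compact metrizable group with nonabelian identity component. Such a group has a Lie quotient with the same property, and functions on the quotient can be lifted.
\end{rem}

\subsection{Spherical harmonics}

For a bounded $m \colon \N \to \C$, let $S_m$ multiply the harmonics of degree $N$ on $\Sph^d$ by $m(N)$. On the sphere the blow-up can be done with the familiar highest weight harmonics, which concentrate on a great circle.

\begin{prop}\label{prop:sphere}
Let $d \ge 2$. If the multipliers $S_{m_k}$ are uniformly bounded on $L_p(\Sph^d)$ and $N_k\to\infty$, then $m_k(N_k+2)-m_k(N_k)\to0$.
\end{prop}

\begin{proof}
By duality we may assume that $p<2$, and by scaling that the norms are at most $1$. Along a subsequence of any given subsequence, $m_k(N_k+q)$ converges to a limit $\widetilde m(q)$ for every $q \in \Z$. It suffices to prove that $\widetilde m(2)=\widetilde m(0)$. Let $T$ be the Fourier multiplier on the circle with symbol $\widetilde m$, which is bounded on $L_2$.

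\emph{Blow-up.} Write the points of $\Sph^d$ as $x=(z,w) \in \C\times\R^{d-1}$, with $z=x_1+ix_2=(1-|w|^2)^{1/2}e^{it}$. The surface measure is $dt\,dw$, and $z^N$ is a harmonic of degree $N$. Given a trigonometric polynomial $f(t)=\sum c_qe^{iqt}$, put $F_k=\sum c_qz^{N_k+q}$ for large $k$.

Let $\zeta(t)=A\cos t+B\sin t$ with $A,B \in \R$. Let $Y$ be the antisymmetric matrix with $Yx=(Ax_3,Bx_3,-Ax_1-Bx_2,0,\dots,0)$, and let $R_k=\exp(N_k^{-1/2}Y)$. If $x$ has coordinates $t$ and $w=N_k^{-1/2}\xi$, then $R_kx$ has coordinates $t+o(1)$ and $N_k^{-1/2}(\xi-\zeta(t)e_1+o(1))$, where $e_1$ is the first basis vector of $\R^{d-1}$. Therefore
\[ |F_k(R_kx)| \to |f(t)|\,e^{-\frac12|\xi-\zeta(t)e_1|^2}, \qquad |S_{m_k}F_k(R_kx)| \to |Tf(t)|\,e^{-\frac12|\xi-\zeta(t)e_1|^2}. \]
Both sequences are dominated by $C'\exp(-\frac14(|\xi|-C')_+^2)$ with $C'$ independent of $k$.

Now take finitely many such functions $\zeta_j$, with rotations $R_{j,k}$, and apply $S_{m_k}$ to the vector valued function $(F_k\circ R_{j,k})_j$. Since $S_{m_k}$ commutes with rotations, dominated convergence gives
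\begin{equation}\label{eq:weighted}
\int|Tf|^pW\,dt \le \int|f|^pW\,dt, \qquad W(t)=\int_\R\Big(\sum_je^{-(u-\zeta_j(t))^2}\Big)^{\frac p2}du.
\end{equation}
The remaining $d-2$ variables contribute the same factor to both sides. As $W$ is bounded, \eqref{eq:weighted} extends to every $f \in L_2$.

\emph{Locality.} Let $t_0\not\equiv t_1$ modulo $\pi$. Choose linear combinations $\sigma,\omega$ of $\cos$ and $\sin$ with $\omega(t_0)=\omega(t_1)=1$, $\sigma(t_0)=0$ and $\sigma(t_1)=4$. The sets
\[ I=\{\tfrac12\le|\omega|\le2,\ |\sigma/\omega|\le2\}, \qquad J=\{\tfrac12\le|\omega|\le2,\ \sigma/\omega\ge3\} \]
are $\pi$-periodic neighbourhoods of $t_0$ and $t_1$. With the notation of Lemma~\ref{lem:perron}, take
\[ \zeta_j=2M(s_j\sigma+b_j\omega)=2M\omega\,\ell_j(\sigma/\omega). \]
For $t \in J$ the points $\zeta_j(t)$ are $1$-separated, so $W(t) \ge cM$. For $t \in I$ their $1$-neighbourhood has measure at most $104M/n$. Bound the Gaussian by a rapidly convergent sum of translates of $\chi_{[-1,1]}$, and use the subadditivity of $x^{p/2}$ and H\"older's inequality. This gives
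\[ W(t) \le C\int_\R\Big(\sum_j\chi_{[-1,1]}(u-\zeta_j(t))\Big)^{\frac p2}du \le CMn^{\frac p2-1} \qquad (t \in I). \]
Letting $n\to\infty$ in \eqref{eq:weighted}, we get $\chi_JT\chi_I=0$. By compactness, the same holds for any two disjoint closed $\pi$-periodic sets $I$ and $J$.

Apply Lemma~\ref{lem:commutator} with $h=\cos2t$ and with $h=\sin2t$. All the integrands vanish, so $T$ commutes with multiplication by $e^{2it}$. Hence $\widetilde m(2)=\widetilde m(0)$.
\end{proof}

\begin{proof}[Proof of Theorem \emph{C}]
If $S_E$ is bounded, Proposition~\ref{prop:sphere} gives $\chi_E(N+2)=\chi_E(N)$ for all large $N$, so $E$ has one of the four forms. Conversely, the projections onto even functions, onto odd functions and onto finitely many degrees are bounded. If $E_k$ are finite sets and $N_k=\max E_k\to\infty$, then $\chi_{E_k}(N_k)-\chi_{E_k}(N_k+2)=1$. So no subsequence of $S_{E_k}$ is uniformly bounded.
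\end{proof}

\subsection{Other homogeneous spaces}

Theorem B does not descend to every quotient of $\G$. Let $n \ge 3$, and let $E$ be the set of representations of $\SU(n)$ on homogeneous holomorphic polynomials. It lies on an edge of the Weyl chamber. On $\Sph^{2n-1}=\SU(n)/\SU(n-1)$, the operator $S_E$ is the Cauchy--Szeg\H{o} projection, which is bounded on $L_p$ for $1<p<\infty$ \cite[Chapter 6]{Ru2}. By Theorem B, it is unbounded on $L_p(\SU(n))$ for every $p\neq2$.

We expect an analogue of Theorem A on all compact symmetric spaces, but have only treated groups and, without a rate, spheres. We make no claim that the logarithmic exponent is optimal. Finally, our partial sums keep or discard each irreducible representation as a whole. Whether the individual matrix coefficients can be ordered into a Schauder basis of $L_p(\G)$ is a different question, which the present argument does not decide.

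\end{document}
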